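# Blowup with loss of energy for the unforced Navier–Stokes equations on a closed manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large dimension we construct a closed Riemannian manifold and a smooth solution of the unforced Navier–Stokes equations on it that blows up in finite time. All but an arbitrarily small fraction of the initial kinetic energy concentrates on a submanifold and disappears at the blowup time, without having been dissipated by viscosity. Hence the energy equality fails for every Leray–Hopf solution with this smooth initial datum.

## 1. Introduction

On a closed Riemannian manifold $M$, the Navier–Stokes equations of Ebin and Marsden [EM] are
$$
\partial_tU+\nabla_UU+\operatorname{grad}\pi=\nu(\Delta_BU+\operatorname{Ric}U),\qquad \operatorname{div}U=0. \tag{NS}
$$
Here $\Delta_B$ is the Bochner Laplacian, and the right side equals $2\nu\operatorname{div}\operatorname{Def}U$. Smooth solutions satisfy
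$$
\|U(t)\|_{L^2}^2+4\nu\int_0^t\|\operatorname{Def}U\|_{L^2}^2\,dt'=\|U(0)\|_{L^2}^2. \tag{E}
$$
Simonett and Wilke [SW] prove local well-posedness in critical spaces. They show that in dimension two every solution is global and converges to a Killing field. In higher dimensions they prove convergence for those solutions that are global.

Two questions going back to Leray [Le] remain. Is every smooth solution global? If not, can a singularity destroy energy, so that (E) becomes a strict inequality for Leray–Hopf weak solutions?

**Previous results.** OpenAI [OA] constructed blowup in $\mathbb R^3$ with a smooth external force, and Lei and Ren [LR] simplified the proof. Constantin, Ignatova and Vicol [CIV] found an obstruction to making the force in that construction analytic, and in particular zero. Alpöge and Buckmaster have announced unforced Type I blowup through a discretely self-similar profile; we know this only through the report in [LR, §1.3].

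The equality (E) is known under extra regularity [Li, CL]. Leslie and Shvydkoy [LS] proved in dimension three that it persists at a first singular time of Type I, meaning $\|U(t)\|_\infty\lesssim(T-t)^{-1/2}$. Convex integration gives weak solutions that violate (E), but outside the Leray–Hopf class [BV].

**Theorem 1.** *There are positive integers $d_0$ and $\beta$ with the following property. Let $d\ge d_0$, $\nu>0$ and $0<\varepsilon_0<1/2$. Then there exist a closed connected $d$-manifold $M$ with a $C^\infty$ metric, a closed submanifold $S$ of positive codimension, a time $T<\infty$, and a solution $U\in C^\infty([0,T)\times M)$ of (NS) such that:*

*(a) $\|U(t)\|_{L^\infty}\asymp(T-t)^{-\beta}$, and $U$ is bounded outside each neighbourhood of $S$;*

*(b) $\liminf_{t\uparrow T}\int_{\mathcal O}|U(t)|^2\ge(1-\varepsilon_0)\|U(0)\|_{L^2}^2$ for each neighbourhood $\mathcal O$ of $S$;*

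*(c) $U(t)$ converges weakly in $L^2$ to a field $U_T$ with $\|U_T\|_{L^2}^2\le\varepsilon_0\|U(0)\|_{L^2}^2$.*

**Corollary 2.** *For every Leray–Hopf solution with datum $U(0)$, the left side of (E) at $t=T$ is at most $2\varepsilon_0\|U(0)\|_{L^2}^2$. For at least one such solution this holds for all $t\ge T$.*

*Proof.* By weak–strong uniqueness and weak continuity, each such solution equals $U$ before $T$ and $U_T$ at $T$. By (E) and (b), the energy dissipated on $[0,T]$ is at most $\varepsilon_0\|U(0)\|_{L^2}^2$. For the last claim, continue with a Leray–Hopf solution starting from $U_T$. ∎

To our knowledge, this is the first failure of the energy equality for an unforced Leray–Hopf solution with smooth data, on a closed manifold or a Euclidean space of any dimension. It also appears to be the first unforced Type II singularity in these settings. The proof uses none of the blowup results above.

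The dimension is very large and the metric is designed for the purpose. We use the intrinsic formulation [SW, (1.3)] and do not claim that $M$ is a Euclidean hypersurface. We claim nothing about flat space, dimension three, or the Hodge Laplacian as viscosity.

**Idea of the proof.** The manifold fibres over a flat torus, and the fibre components of the velocity act as scalar fields on that torus. One component, $\theta_0$, carries almost all the energy. A rapidly oscillating flow on the torus works against an oscillating pressure gradient and moves this energy towards a point, while the base positions of the particles barely change. The force that maintains the oscillation is exerted by other fibre components. These are steered by a finite feedback circuit, which is itself part of the fluid.

Programming a fluid in this way was proposed by Tao [T1]. He embedded quadratic ODEs into Euler flows on manifolds in [T2]; see also [CMP]. We borrow his quadratic gates, his covelocity formulation and his normalization of volume by an extra circle. Our linear couplings come from the Ricci term in the viscosity. The circuit uses classical high-gain integral feedback, and the last step is a shooting argument as in [BK, MZ].

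## 2. Notation

Replacing $U(t)$ by $\nu U(\nu t)$ reduces the theorem to $\nu=1$. Taking products with circles reduces it to a single dimension $d_0$.

Put $\epsilon=1/100$, $\gamma=(1-\epsilon)/2$ and $L=200$. The letter $P$ denotes an absolute exponent, which may increase from line to line. It never depends on the parameters chosen next.

Fix $B\ge1000$ exceeding every such $P$ by at least $100$. Then fix $\beta\in198\mathbb N$ with $\beta\ge100B$, and set
$$
n=2\beta/\gamma\in\mathbb N,\qquad m=4\beta,\qquad N=(11\beta+1)/4,\qquad p=\beta(n+2).
$$
The last parameter is a small $\delta>0$ such that $\ell=\delta^\gamma$ is the reciprocal of an integer. Constants in $O$, $\lesssim$ and $\asymp$ may depend on $\beta$, but not on $\delta$ or time. The symbol $o(1)$ refers to $\delta\to0$.

We work on $\mathbb T=(\mathbb R/2\pi\ell\mathbb Z)^n$ for $t_0\le t<0$, where $t_0=-3\delta^2$. The blowup will occur at $(t,x)=(0,0)$. Set
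$$
\kappa=\delta^{-1/2},\qquad \eta=\mathrm e^{-\kappa t},\qquad \tau=(\eta-1)/\kappa,\qquad \Phi=\tau^{-L}.
$$
Then $\tau\asymp|t|$, $\dot\tau=-\eta$ and $\eta=1+O(\tau^{1/2})$.

Let $\phi(x)=\ell^2\bar\phi(x/\ell)$, where $\bar\phi$ is a fixed smooth function on $(\mathbb R/2\pi\mathbb Z)^n$, equal to $|x|^2$ for $|x|\le3$ and positive elsewhere. Define
$$
\sigma=\tau+(\tau^{99}+\phi^{100})^{1/99}\asymp\tau+|x|^{1/\gamma},\qquad \rho=\tau+\phi .
$$
Thus $\tau\le\sigma\lesssim\delta$, $\ \sigma\lesssim\rho\lesssim\sigma^{1-\epsilon}$ and $-\partial_t\sigma\asymp1$.

Write $A\in S^a$ if $|\partial_t^i\nabla^jA|\lesssim\sigma^{a-i-j\gamma}$ for $i+j\le10$. For example, $\sigma^a\in S^a$.

An *oscillation of order $a$* is a finite sum $A=\sum_{j\ne0}\mathrm e^{\mathrm ij\Phi}A_j$ with $A_j\in S^a$. Its approximate primitive $A'=\sum\mathrm e^{\mathrm ij\Phi}A_j/(\mathrm ij\dot\Phi)$ satisfies
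$$
|\nabla^lA'|+|\nabla^l(\partial_tA'-A)|\lesssim\tau^L\sigma^{a-l\gamma}\qquad(l\le4). \tag{2.1}
$$
Given a divergence-free field $u$ on $\mathbb T$ and a positive function $g(x)$, put
$$
H=\partial_t-\Delta,\quad D_t=\partial_t+u\cdot\nabla,\quad \mathcal D=D_t-\Delta+\kappa,\quad \mathcal D_g=\mathcal D-\nabla\log g\cdot\nabla .
$$
The Leray projection is denoted by $\mathbb P$.

## 3. Systems contained in the Navier–Stokes equations

Consider a divergence-free field $u$ on $\mathbb T$ and finitely many real scalar unknowns $m_\mu$. Each scalar is of one of three kinds: *plain*, a *rotor*, or a member of a *chain* $(z_1,\dots,z_d)$. Two plain variables $\theta_1,\theta_2$ are distinguished.

Each scalar has a fixed smooth function $g_\mu(x)\asymp1$ with $|\nabla g_\mu|+\ell|\nabla^2g_\mu|\lesssim1$. We require $g_\mu=1$ for rotors, chain variables, $\theta_1$ and $\theta_2$. Put $V_\mu=g_\mu m_\mu$.

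Call a system *admissible* if
$$
\mathcal Du+\nabla\pi=\tfrac12\sum_\mu V_\mu^2\,\nabla(1/g_\mu), \tag{3.1}
$$
and each $\mathcal D_{g_\mu}m_\mu$ is the sum of the following contributions.

- **Rotors.** A rotor $c$ is attached to an ordered pair $(\mu,\lambda)$ of distinct plain variables other than $\theta_1,\theta_2$. It contributes $cV_\lambda$ to the equation for $m_\mu$ and $-cV_\mu$ to that for $m_\lambda$.
- **Chains.** A chain contributes $-\theta_2z_j+\theta_1z_{j-1}$ to the equation for $z_j$, where $z_0=0$. It contributes $-\sum z_jz_{j-1}$ to that for $\theta_1$ and $\sum z_j^2$ to that for $\theta_2$.
- **Wires.** A wire joins any two distinct scalars. It contributes $a(x)V_\lambda$ to the equation for $m_\mu$ and $a(x)V_\mu$ to that for $m_\lambda$. Here $a$ is smooth and $O(1)$.
- **Timed wires.** A timed wire acts like a rotor, with $c$ replaced by a prescribed finite sum $\sum_{l\ge1}a_l\eta^l$, where the $a_l=O(1)$ are constants.

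The pattern of couplings and the degrees of these polynomials must be independent of $\delta$.

**Proposition 3.** *For small $\delta$, each admissible system determines a closed connected Riemannian manifold $M$, of dimension independent of $\delta$, that fibres over $\mathbb T$. Its volume pushes forward to a multiple of $dx$. Every smooth solution of the system gives a smooth solution of (NS) with $\nu=1$ and*
$$
|U|^2=|u|^2+\sum_\mu g_\mu m_\mu^2+O(1).
$$

*Proof.* Replace each term $a_l\eta^l$ of a timed wire by a new rotor obeying $\mathcal Dc=-(l-1)\kappa c$. The function $a_l\eta^l$ solves this equation for every $u$.

*Step 1: the fibre.* We build a closed manifold $Y$ with a coframe $(\vartheta^\mu)$ having constant structure coefficients. Each plain variable gets a circle with $\vartheta^\mu=ds^\mu$. These circles have length one, except those of $\theta_1,\theta_2$, whose coordinates we call $s^1,s^2$. Each rotor gets a principal circle bundle over this torus, with connection form satisfying $d\vartheta^c=ds^\mu\wedge ds^\lambda$.

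For a chain of length $d$, let $(\mathsf Nw)_j=w_{j+1}$, with $w_{d+1}=0$. On $\mathbb R^2\times\mathbb R^d\times\mathbb R^d$ consider the vectors of one-forms
$$
\vartheta=\mathrm e^{s^2-s^1\mathsf N}dw,\qquad \bar\vartheta=\mathrm e^{-s^2-s^1\mathsf N}d\bar w .
$$
Divide each plane $(w_j,\bar w_j)$ by the lattice $\{(a+b\sqrt2,\,a-b\sqrt2):a,b\in\mathbb Z\}$. Let $D$ be the greatest chain length and let $\upsilon=3+2\sqrt2$. The commuting maps
$$
(s^1,w,\bar w)\mapsto(s^1+D!,\ \mathrm e^{D!\mathsf N}w,\ \mathrm e^{D!\mathsf N}\bar w),\qquad
(s^2,w,\bar w)\mapsto(s^2+\log\upsilon,\ \upsilon^{-1}w,\ \upsilon\bar w)
$$
preserve the lattice and the forms. The quotient is a torus bundle over the $(s^1,s^2)$-torus, and
$$
d\vartheta^j=ds^2\wedge\vartheta^j-ds^1\wedge\vartheta^{j+1},\qquad\vartheta^{d+1}=0.
$$

Let $Y$ be the fibre product of all these bundles, times one more circle. Set $g=1$ for the forms $\bar\vartheta^j$, and choose $g$ for the last circle so that $\prod g_\mu=1$. The coefficients $m_\mu$ of these extra forms are set to zero.

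*Step 2: the equations.* Give $M'=\mathbb T\times Y$ the metric $\mathsf g=dx^2+\sum g_\mu^{-1}(\vartheta^\mu)^2$, and put $U^\flat=u^\flat+\sum m_\mu\vartheta^\mu$. The volume density does not depend on $x$. Each field of the dual frame on $Y$ has constant divergence, which vanishes by compactness. So $\operatorname{div}U=0$.

We have $\vartheta^\mu(U)=V_\mu$ and
$$
\iota_UdU^\flat=\iota_udu^\flat+\sum_\mu\big((u\cdot\nabla m_\mu)\vartheta^\mu-V_\mu\,dm_\mu+m_\mu\,\iota_Ud\vartheta^\mu\big).
$$
Up to an exact form, the terms $V_\mu\,dm_\mu$ give the force in (3.1). The terms with $d\vartheta^\mu$ give exactly the rotor and chain contributions.

The form $d^*dU^\flat$ also has coefficients depending only on $(t,x)$. We identify it by pairing with a second field $\tilde U$ of this type:
$$
\langle dU^\flat,d\tilde U^\flat\rangle=\langle du^\flat,d\tilde u^\flat\rangle+\sum g_\mu\nabla m_\mu\cdot\nabla\tilde m_\mu+\mathsf S(U,\tilde U).
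$$
Here $\mathsf S(U,\tilde U)=\langle\sum m_\mu d\vartheta^\mu,\sum\tilde m_\mu d\vartheta^\mu\rangle$ is a bounded symmetric tensor. Hence
$$
d^*dU^\flat=-\Delta u^\flat-\sum g_\mu^{-1}\operatorname{div}(g_\mu\nabla m_\mu)\,\vartheta^\mu+\mathsf S(U,\cdot).
$$
The admissible system therefore gives
$$
\partial_tU^\flat+\iota_UdU^\flat+d^*dU^\flat+d\pi'=\mathsf W(U,\cdot), \tag{3.2}
$$
where
$$
\mathsf W=\mathsf S-\kappa\mathsf g-\sum_{\text{new rotors}}(l-1)\kappa(\vartheta^c)^2+\sum_{\text{wires}}a(x)(\vartheta^\mu\otimes\vartheta^\lambda+\vartheta^\lambda\otimes\vartheta^\mu).
$$

*Step 3: the Ricci term.* By the Weitzenböck formula, (NS) is (3.2) with $2\operatorname{Ric}$ in place of $\mathsf W$. Since $|\operatorname{Ric}_{\mathsf g}|\lesssim\ell^{-1}=o(\kappa)$, the tensor $2\operatorname{Ric}_{\mathsf g}-\mathsf W$ is a Riemannian metric. Nash's embedding theorem [Na] gives smooth functions $f_a$, whose number depends only on $\dim M'$, with
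$$
2\operatorname{Ric}_{\mathsf g}-\mathsf W=4\sum_a df_a^2 .
$$
Let $M$ be the product of $M'$ with a torus, with metric
$$
\mathsf g+\sum_a\big(\mathrm e^{2f_a}dr_a^2+\mathrm e^{-2f_a}d\bar r_a^2\big).
$$
The new fibres have constant volume density, so $d$ and $d^*$ commute with pullback from $M'$. By the warped product formula, the Ricci tensor of $M$ has no mixed part, and its horizontal part is
$$
\operatorname{Ric}_{\mathsf g}-\sum_{a,\pm}\mathrm e^{\mp f_a}\nabla^2\mathrm e^{\pm f_a}=\operatorname{Ric}_{\mathsf g}-2\sum_a df_a^2=\tfrac12\mathsf W .
$$
The pullback of $U^\flat$ therefore solves (NS). ∎

## 4. The system

Choose smooth nondecreasing functions $\chi_1,\chi_2$ of $t/\delta^2$ such that:

- $\chi_1=0$ near $t_0$, and $\chi_1=1$ for $t\ge-2\delta^2$;
- $\chi_2=0$ for $t\le-2\delta^2$, and $\chi_2=1$ for $t\ge-\delta^2$.

Our system will be admissible for $t\ge-\delta^2$. The earlier evolution serves only to produce the datum at time $-\delta^2$.

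### 4.1 The target flow

Let $\chi$ be a fixed smooth radial function of $x/\ell$, equal to one for $|x|\le\ell$ and supported in $|x|\le2\ell$. Put $K=3\beta+10$ and
$$
F=\phi^{100m/99}\in S^m,\qquad Q_0=\eta\tau^{2m}+F^2\asymp\sigma^{2m},\qquad \mathcal M=1+\tau^{\epsilon/2},
$$
$$
\Lambda=\chi_2^2\eta^2\tau^{2K}\mathcal M\,\frac{\chi}{Q_0}\in S^{20-2\beta},\qquad
\Psi=\frac{\gamma}{n-1}\chi_2^2\eta\,\tau^{2m-21}\frac{\chi}{Q_0}\in S^{-21}.
$$
The exponent in $F$ is an integer, so $F$ is smooth. The high powers of $\tau$ absorb the derivatives of $\chi_2$.

For $1\le j\le n$, the field $Y_j=\operatorname{div}(\Psi x)\mathbf e_j-\partial_j(\Psi x)$ is divergence-free. Define
$$
u_*=\sum_j\cos(j\Phi)Y_j,\qquad f_0=-\sum_jj\dot\Phi\sin(j\Phi)Y_j,\qquad f_*=f_0-\sum_j\cos(j\Phi)\nabla(x_j\Lambda).
$$
The approximate primitive $\Xi=u_*'$ is divergence-free, and (2.1) gives
$$
\|\Xi\|_{C^4}+\|\partial_t\Xi-u_*\|_{C^4}\le\tau^{170}. \tag{4.1}
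$$
The field $\sum_jY_j\cdot\nabla Y_j$ is $O(n)$-equivariant and supported in a ball. It is therefore radial, hence a gradient.

Next we compute the mean work done against $f_*$. Put
$$
G=\frac{\tau^{4m-2\beta}}{(\tau^{2m}+F^2)^2}.
$$
For $|x|\le3\ell$ we have $G=\tau^{-\gamma n}\bar G(x/\tau^\gamma)$, where $\bar G=(1+|x|^{2m/\gamma})^{-2}\in L^1(\mathbb R^n)$. Hence $-\partial_\tau G=\gamma\tau^{-1}\operatorname{div}(Gx)$ there. Since $\sum x_jY_j=(n-1)\Psi x$,
$$
\sum_jY_j\cdot\nabla(x_j\Lambda)=(n-1)\operatorname{div}(\Lambda\Psi x)=\chi_2^4\mathcal M\,\partial_tG+O(\sigma^{-2\beta-1/2}). \tag{4.2}
$$
For $|x|\le\ell$ the error comes from $\eta-1$. For $|x|\ge\ell$ every term is within the error, because $\tau\lesssim\sigma^2$ there.

The target value of $\theta_0^2$ is
$$
E=\chi_2^4\mathcal MG+\int_t^0\partial_t(\chi_2^4)\,\mathcal MG\,dt'+\int_{t_0}^t\chi_2^4|\dot{\mathcal M}|G\,dt'+\sigma(t_0,x)^{-2\beta+\epsilon/2}.
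$$
All four terms are nonnegative, and $\partial_tE=\chi_2^4\mathcal M\,\partial_tG$. Moreover $E\in S^{-2\beta}$. The bound $|\nabla^jG|\lesssim\sigma^{-j\gamma}G$ gives $|\nabla^jE|\lesssim\sigma^{-j\gamma}E$. We also have
$$
E=G+O(\sigma^{-2\beta+\epsilon/2})\qquad(t\ge-\delta^2). \tag{4.3}
$$
Set $\Theta_0=\sqrt E$, and $\Theta_i=\sigma(t_0,x)^{i-\beta}+\int_{t_0}^t\Theta_{i-1}\,dt'$ for $i=1,2$. Then $|\nabla^j\Theta_i|\lesssim\sigma^{i-\beta-j\gamma}$ and
$$
\sigma^{-\beta+\epsilon/4}\lesssim\Theta_0\lesssim\sigma^{-\beta},\qquad \Theta_1\asymp\sigma^{1-\beta},\qquad \Theta_2\asymp\sigma^{2-\beta}. \tag{4.4}
$$
If $\sigma\ge\delta^2/2$, the lower bounds come from the terms containing $\sigma(t_0,x)$. Otherwise, integrate over the earlier times with $\tau(t')\in[\sigma,2\sigma]$, at which $\chi_2=1$ and $G\asymp\sigma^{-2\beta}$.

### 4.2 Signals

Let $\mathcal K=\{K,\ K+\epsilon/4,\ m-111\}$. For $k\in\mathcal K\cup(\mathcal K+m)$ and $0\le j\le n$, introduce a complex unknown $\alpha_{k,j}$, called a *signal*. Its real and imaginary parts are plain variables. Note that $3\beta\le k\le8\beta$.

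The target of $\alpha_{k,j}$ is $\alpha^*_{k,j}=\eta\tau^k\mathrm e^{\mathrm ij\Phi}$ for $t\ge-2\delta^2$. We extend it back to $t_0$ as a solution of
$$
\mathcal D\alpha^*=\chi_1\Omega\alpha^*,\qquad \Omega=\eta(\mathrm ijL\tau^{-L-1}-k\tau^{-1}),
$$
independent of $x$. Then $|\alpha^*|\asymp\tau^k$. If an expression is linear in the signals, a star on it means that each signal is replaced by its target.

Every component of $f_*$ is a linear combination, with constant coefficients, of the real and imaginary parts of $\chi_2^2$ times
$$
\eta^2\tau^{2k}\mathrm e^{\mathrm ij\Phi}\,\partial_l\Big(\frac{x_i\chi}{Q_0}\Big)
=\frac{\eta\tau^m\alpha^*_{k,0}}{Q_0}\cdot\frac{b_1\alpha^*_{k+m,j}}{Q_0}+\frac{F\alpha^*_{k,0}}{Q_0}\cdot\frac{b_2\alpha^*_{k,j}}{Q_0},\qquad k\in\mathcal K.
$$
Here $b_1=\partial_l(x_i\chi)\in S^0$ and $b_2=Fb_1-2x_i\chi\,\partial_lF\in S^m$.

Choose $\zeta_l=\ell\bar\zeta_l(x/\ell)$, with $\bar\zeta_l$ fixed, smooth and periodic, such that $\zeta_l=x_l$ for $|x|\le2\ell$. We obtain a finite sum
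$$
f_*=\sum2R_1^*R_2^*\,\nabla\zeta_l,\qquad R_1=\chi_2\frac{a\operatorname{Re}\alpha_{k,0}}{Q_0},\qquad R_2=\chi_2\frac{\operatorname{Re}(b\,\alpha_{k',j})}{Q_0}. \tag{4.5}
$$
In each term $k\in\mathcal K$, $k'\in\{k,k+m\}$, $a\in\{\eta\tau^m,F\}$ and $b=b(x)\in S^{k+m-k'}$.

### 4.3 Feedback units

A *unit* is a subsystem whose output $gv_1$ follows a reference $R$. Its data are:

- a function $g(x)$;
- two expressions $R$ and $h$, linear in the signals;
- a function $Q=Q_1(t)+Q_2(x)$ and integers $q,r$ with $\sigma^{q+r}\lesssim Q\lesssim\sigma^q$;
- a number $e$, such that $\sigma^e$ is the nominal size of $R$.

Its unknowns are plain variables $v_0,v_1,v_3$, a rotor $v_2$ attached to $(v_1,\theta_0)$, and four chains $z^i$, $0\le i\le3$, of lengths
$$
d_0=2\beta-4,\quad d_1=3\beta+q-8,\quad d_2=d_1-5-r,\quad d_3=d_2+\beta-6-r .
$$
The function $g$ belongs to $v_1$; all other scalars have $g_\mu=1$. Write $Z^i=z^i_{d_i}$, $V_1=gv_1$, and $V_i=v_i$ for $i\ne1$. The equations of the unit are
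$$
\begin{aligned}
\mathcal Dv_0&=Q(V_1-R)-Z^0+\textstyle\sum_iz^i_1,\\
\mathcal D_gv_1&=\theta_0v_2-Z^1+(Q_2-Q_1)v_0+h,\\
\mathcal Dv_2&=v_3-Z^2,\\
\mathcal Dv_3&=v_2-Z^3,\\
\mathcal Dz^i_j&=-\theta_2z^i_j+\theta_1z^i_{j-1}+\mathbf 1_{j=1}v_0-\mathbf 1_{j=d_i}V_i .
\end{aligned}\tag{4.6}
$$
We use two families of units.

**Force units.** For each term of (4.5) and each sign, take
$$
g=(1\pm\zeta_l)^{-1},\quad R=R_1\pm R_2,\quad h=0,\quad Q=Q_0,\quad (e,q,r)=(k-m,\,2m,\,0).
$$
By polarization,
$$
f_*=\tfrac12\sum_{\text{force units}}(R^*)^2\,\nabla(1/g). \tag{4.7}
$$

**Signal units.** Put
$$
Q^{(l)}=\eta\tau^{L+1}+l\phi^{2L+2},\qquad \Pi=\prod_{l=1}^{2m}\frac{l\phi^{2L+2}}{Q^{(l)}}\in[0,1].
$$
Partial fractions give constants $c_l$ with $\sum_lc_l\eta\tau^{L+1}/Q^{(l)}=1-\Pi$.

For each signal $\alpha=\alpha_{k,j}$ and each $1\le l\le2m$, take two units with
$$
g=1,\qquad Q=Q^{(l)},\qquad (e,q,r)=(k-2L-2,\,L+1,\,L+1).
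$$
Their pairs $(R,h)$ are the real part and the imaginary part of
$$
\chi_1\big(c_l\,\eta\tau^{L+1}\Omega\,\alpha/Q^{(l)},\ \alpha\big).
$$

For every unit, $e\ge10-\beta$. Writing $\partial^{\le k}$ for all derivatives $\partial_t^i\nabla^j$ with $2i+j\le k$, the formulas give
$$
|R^*|\lesssim\sigma^e,\qquad |\nabla R^*|\lesssim\sigma^{e-1/2},\qquad |\partial^{\le6}R^*|+|\partial^{\le6}h^*|\lesssim\sigma^{e-P}. \tag{4.8}
$$
For force units, also $|\nabla^jR^*|\lesssim\sigma^{e-j\gamma}$. The coefficient of a signal $\alpha_{k,j}$ in $R$ or $h$ is $O(\sigma^{e-k-P})$, together with its derivatives $\partial^{\le2}$.

### 4.4 The remaining equations

The velocity $u$ obeys (3.1). The three plain variables $\theta_i$ obey
$$
\mathcal D\theta_0=\theta_1-\sum v_2V_1,\qquad \mathcal D\theta_1=\theta_0+\theta_2-\sum z_jz_{j-1},\qquad \mathcal D\theta_2=\theta_1+\sum z_j^2, \tag{4.9}
$$
with sums over all units and chains. Each signal obeys
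$$
\mathcal D\alpha=\sum_l\big(v_1^{l,\mathrm{Re}}+\mathrm iv_1^{l,\mathrm{Im}}\big)+\mathfrak r, \tag{4.10}
$$
where the sum is over its own signal units.

To define $\mathfrak r$, note that for $t\ge-\delta^2$ every term $-QR$ in (4.6) consists of wires and timed wires from signals to $v_0$. The rules of Section 3 require matching return terms, and $\mathfrak r$ is their sum. It is a combination, with bounded coefficients, of the variables $v_0$ of the units whose reference contains $\alpha$. We use the same expression for earlier times.

The system (3.1), (4.6), (4.9), (4.10) is admissible for $t\ge-\delta^2$. In particular, $h$ is the return term of the wire from $v_1$ to $\alpha$, and $(Q_2-Q_1)v_0$ is the return term of $QV_1$.

## 5. Estimates

### 5.1 Initial data and bootstrap assumptions

For each signal put $\psi=\alpha-\alpha^*$ and $\xi=\psi/\alpha^*$. Extend periodically to $\mathbb R^n$ and define
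$$
\hat\xi(s,y)=|t|^{-N}(\xi+\Xi\cdot\nabla\xi)(t,x),\qquad s=-\log|t|,\quad y=x/\sqrt{|t|}.
$$
Let $\|\cdot\|$ be the norm of $L^2(\mathrm e^{-|y|^2/4}dy)$. The self-adjoint operator $\Delta-\frac12y\cdot\nabla+N$ has eigenvalues $N-j/2$, $j\ge0$, all of modulus at least $1/4$. Let $\hat\xi_\pm$ be the positive and negative spectral parts, collected over all signals. The part $\hat\xi_+$ lies in a finite-dimensional space $\mathcal H$ of polynomials.

At time $t_0$, let $u$ and all unit variables vanish, and let $\theta_i=\Theta_i$. For $\mathbf a\in\mathcal H$ with $\|\mathbf a\|\le\delta^{1/2}$, choose the initial $\hat\xi$ as follows. It is linear in $\mathbf a$, supported in $|y|\le1$ modulo periods, of $C^2$ norm $O(\delta^{1/2})$, and satisfies $\hat\xi_+=\mathbf a$. Such a choice exists because $C_c^\infty(B_1)$ projects onto $\mathcal H$, and periodization changes the projection by $o(1)$.

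The system is semilinear parabolic. It has a unique local smooth solution, which depends continuously on $\mathbf a$ and continues as long as it is bounded. Near $t_0$, the field $u$ and all unit variables vanish.

In each unit put $\Gamma=\mathcal D_g(R^*/g)-h^*$ and define approximate values
$$
\bar v_1=\frac Rg,\qquad \bar v_2=\frac{\Gamma}{\theta_0}-\frac{R^*}{\theta_0\theta_2},\qquad \bar v_3=\mathcal D\Big(\frac\Gamma{\theta_0}\Big),\qquad \bar Z^1=-\frac{R^*}{\theta_2}.
$$
The other approximate values are zero. For each variable $v$ of the unit, let $\tilde v=v-\bar v$. Set
$$
e_v=e+q\ \text{ for }v_0,\qquad e_v=e\ \text{ for }v_1,v_2,\qquad e_v=e-2\beta\ \text{ otherwise}.
$$
Put $B'=B$ for force units and $B'=2B$ for signal units.

Fix $t_1<0$. We regard all functions as defined on the fixed torus $(\mathbb R/2\pi\mathbb Z)^n$. For $p\le p'<\infty$, write $\|\cdot\|_{p'}$ for the space-time $L^{p'}$ norm over $[t_0,t_1]$. The bootstrap assumptions on $[t_0,t_1]$ are:

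- **(B1)** $|u-u_*|\le1$.
- **(B2)** $\frac12\le\theta_i/\Theta_i\le2$ for $i=0,1,2$.
- **(B3)** $|\psi_{k,j}|\le\rho^{k+N}$ for every signal.
- **(B4)** $\|\sigma^{B'-3\beta-e_v}\tilde v\|_p+\|\sigma^{B'-2\beta-e_v}\partial^{\le2}\tilde v\|_p\le1$ for every unit variable.
- **(B5)** $\|\hat\xi_+\|\le\delta^{1/2}$.

**Proposition 4.** *Let $\delta$ be small, independently of $t_1$ and $\mathbf a$, and assume (B1)–(B5). Then (B1)–(B4) hold with strict inequalities. Whenever equality holds in (B5), $\frac d{dt}\|\hat\xi_+\|>0$. Moreover,*
$$
\theta_0^2=E+O(\sigma^{-2\beta+3\epsilon/4}), \tag{5.1}
$$
*and every other unknown is $O(\sigma^{1-\beta})$.*

The proof occupies the rest of this section.

### 5.2 Linear tools

Put $I_b(v)=\sum_{j\le2}\|\sigma^{b-1}\nabla^jv(t_0)\|_\infty$. For real $b$, $\frac12\le a\le\frac\beta2$ and $c>0$, we have
$$
\|\sigma^{b-a}\nabla v\|_{p'}\le c\|\sigma^b\nabla^2v\|_{p'}+C_c\|\sigma^{b-2a}v\|_{p'}, \tag{5.2}
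$$
$$
\|\sigma^b\partial^{\le2}v\|_{p'}\lesssim\|\sigma^bHv\|_{p'}+\|\sigma^{b-42}v\|_{p'}+I_b(v), \tag{5.3}
$$
$$
\|\sigma^{b+1}v\|_\infty+\|\sigma^{b+1+a}\nabla v\|_\infty\lesssim\|\sigma^bv\|_p+\|\sigma^{b+2a}\partial^{\le2}v\|_p+I_b(v), \tag{5.4}
$$
$$
\|\sigma^b\mathbb Pv\|_{p'}\lesssim\|\sigma^bv\|_{p'}\qquad(0\le b\le\beta). \tag{5.5}
$$

Estimate (5.2) is interpolation on balls of radius comparable to $\sigma^a$.

For (5.3), apply maximal regularity for the heat equation [LSU] to $\sigma^bv$ and use (5.2). Since $|u|\lesssim\sigma^{-21}$, the same estimate holds with $\mathcal D$ or $\mathcal D_g$ in place of $H$.

Estimate (5.4) is the parabolic Sobolev embedding on backward cylinders of radius $\sigma^a$, with $v$ extended by $v(t_0)$ before $t_0$. The scaling loss is $\sigma^{-a(n+2)/p}\le\sigma^{-1}$.

For (5.5), note that $\sigma^{bp'}\asymp(\tau^\gamma+|x|)^{bp'/\gamma}$, where $|x|$ is the distance to the lattice $2\pi\ell\mathbb Z^n$. The exponent lies in $[0,np'/2]$. These are therefore $A_{p'}$ weights, uniformly in $t$ and $\delta$, and the weighted Calderón–Zygmund theorem [CF] applies.

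In every use below, $I_b$ is zero or is bounded directly from the initial data.

### 5.3 Consequences of the assumptions

By (B4) and (5.4) with $a=\beta/2$,
$$
|\tilde v|\lesssim\sigma^{e_v+3\beta-B'-1},\qquad |\nabla\tilde v|\lesssim\sigma^{e_v+5\beta/2-B'-1}. \tag{5.6}
$$
In particular, all chain variables are $O(\sigma^{-2B-1})$. Also $|\Gamma|\lesssim\sigma^{e-P}$, so $|v_2|\lesssim\sigma^{e+\beta-P}$.

By (5.6) and the partial fraction identity, (4.10) reads
$$
\mathcal D\alpha=\chi_1\Omega(1-\Pi)\alpha+O(\sigma^{k+3\beta-3B}).
$$
To bound $\mathfrak r$ we used that $e+q\ge k-L-1$ for every unit whose reference contains $\alpha_{k,j}$.

Since $\Pi\lesssim\min(1,\phi^2/\tau)^{2m(L+1)}$, we have $|\Omega\Pi\alpha^*|\lesssim\phi^{2(k-L-1)}$. As $k\ge3\beta$, it follows that
$$
\mathcal D\psi=\chi_1\Omega(1-\Pi)\psi+O(\rho^{k+N+1}). \tag{5.7}
$$
Next, $|\Omega(1-\Pi)|\lesssim\sigma^{-2L-2}$, and $(1-\epsilon)(k+N)\ge k+2.64\beta$ because $k\le8\beta$. So (B3) and (5.7) give $|\psi|+|\mathcal D\psi|\lesssim\sigma^{k+2.6\beta}$. By (5.3) and (5.4),
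$$
|\nabla\psi|\lesssim\sigma^{k+2.6\beta-P},\qquad \|\sigma^{P-k-2.6\beta}\partial^{\le2}\psi\|_p\lesssim1. \tag{5.8}
$$
The output error $\tilde V=V_1-R^*=g\tilde v_1+R-R^*$ therefore satisfies
$$
|\tilde V|+|\nabla\tilde V|\lesssim\sigma^{e+5\beta/2-3B},\qquad \|\sigma^{B'-2\beta-e}\partial^{\le2}\tilde V\|_p\lesssim1. \tag{5.9}
$$
By (4.7), the force in (3.1) is $f_*+\tilde f$, where $\tilde f=\frac12\sum(2R^*\tilde V+\tilde V^2)\nabla(1/g)$. Since $2e+2\beta\ge20$,
$$
|\tilde f|+|\nabla\tilde f|\le1,\qquad \|\sigma^{B-20}\partial^{\le2}\tilde f\|_p\lesssim1. \tag{5.10}
$$
The gain of $20$ in this exponent is what will close (B4).

### 5.4 Regularity of the coefficients

Call a function $v$ *moderate* if $\|\sigma^Pv\|_{p'}\le C_{p'}$ for every finite $p'\ge p$. Products of moderate functions are moderate.

As $f_*-f_0$ is a gradient,
$$
Hu=\mathbb P(f_0+\tilde f-u\cdot\nabla u-\kappa u),\qquad |\partial^{\le2}f_0|\lesssim\sigma^{-P}.
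$$
Estimates (5.2), (5.3), (5.5) and the first bound of (5.10) show that $\partial^{\le2}u$ is moderate. Applying them to $\nabla u$ shows that $\partial^{\le3}u$ is moderate. Applying them to $\nabla^2u$ and $\partial_tu$, with the second bound of (5.10), gives
$$
\|\sigma^{B-20}\partial^{\le4}u\|_p\lesssim1. \tag{5.11}
$$

By (4.9) and Section 5.3, $|\mathcal D\theta_i|\lesssim\sigma^{-P}\theta_i$. Hence $\theta_i^{-1}\partial^{\le2}\theta_i$ is moderate, and
$$
|\nabla\theta_i|+|\mathcal D\theta_i|\lesssim\sigma^{-P}\theta_i. \tag{5.12}
$$
In the equation for $\theta_0$, substitute $v_2=\bar v_2+\tilde v_2$ and $V_1=R^*+\tilde V$. The function $\Gamma$ is affine in $u$, with coefficients controlled by (4.8). So (5.6) and (5.9) show that $\theta_0^{-1}\nabla H\theta_0$ is moderate. By (5.3), so is $\theta_0^{-1}\partial^{\le3}\theta_0$.

Now apply $\nabla^2$ and $\partial_t$ to that equation. The derivatives of top order of $\tilde v_2$ and $\tilde V$ are controlled in $L^p$ by (B4) and (5.9), and they multiply factors that are bounded pointwise. As $\beta\ge100B$, these terms contribute $O(1)$ after division by $\theta_0$. Thus
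$$
\|\sigma^P\theta_0^{-1}\partial^{\le4}\theta_0\|_p\lesssim1. \tag{5.13}
$$

### 5.5 Stability of the units: improvement of (B4)

Fix a unit. The gain of its $i$th chain is $A_i=\theta_1^{d_i-1}\theta_2^{-d_i}\asymp\sigma^{\beta-1-d_i}$. Define scales and rates by
$$
\omega_1=\sigma^e,\quad \omega_0=\frac{Qg\omega_1}{A_0},\quad \omega_2=\frac{A_1\omega_0}{\theta_0},\quad \omega_3=A_2\omega_0,\qquad \lambda_i=\frac{A_i\omega_0}{\omega_i}.
$$
The chain lengths were chosen so that
$$
\lambda_0\asymp\sigma^{3-\beta},\qquad \lambda_1\asymp\sigma^{4-\beta-q}Q,\qquad \lambda_2\asymp\sigma^{5+r}\theta_0,\qquad \lambda_3\asymp\lambda:=\sigma^{6+r-\beta}.
$$
So in the list $\theta_2,\lambda_0,\lambda_1,\lambda_2,\lambda_3$, each term is $o(1)$ times the preceding one.

Give $v_i$ the scale $\omega_i$, and give $z^i_j$ the scale $\omega_0\theta_1^{j-1}\theta_2^{-j}$. The scale of each variable $v$ is $O(\sigma^{e_v})$. Let $X_i$ and $X^i_j$ be the errors $\tilde v_i$ and $\tilde z^i_j$ divided by their scales. With $X_4=0$ and $X^i_0=X_0$, the equations (4.6) become
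$$
\begin{aligned}
HX_i&=\lambda_i(X_{i+1}-X^i_{d_i})+O(\sigma^{-P})(|X|+|\nabla X|)+\mathcal F_i,\\
HX^i_j&=\theta_2(X^i_{j-1}-X^i_j)+O(\sigma^{-P})(|X|+|\nabla X|)+\mathcal F^i_j .
\end{aligned}\tag{5.14}
$$
The $O$-terms contain transport, the term $\kappa X$, and derivatives of the scales, which are bounded using (5.12). They also contain the return terms of the wires, whose normalized coefficients are $O(1/\lambda_3)$.

**The source.** The vector $\mathcal F$ consists of the residuals of the approximate values, divided by the scales. The nonzero residuals are listed below. Sizes and scales are given relative to $\sigma^e$, up to factors $\sigma^{\pm P}$. Sizes are meant in the weighted $L^p$ sense and follow from (4.8) and Sections 5.3 and 5.4.

| Equation | Residual | Size | Scale |
|---|---|---|---|
| $v_1$ | $h-h^*-\mathcal D_g((R-R^*)/g)$ | $\sigma^{2.6\beta}$ | $1$ |
| $v_2$ | $\mathcal D(R^*/(\theta_0\theta_2))$ | $\sigma^{2\beta}$ | $1$ |
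| $v_3$ | $\bar v_2-\mathcal D^2(\Gamma/\theta_0)$ | $\sigma^{\beta}$, except one term | $\sigma^{-\beta}$ |
| $Z^1$ | $R^*-R+\mathcal D(R^*/\theta_2)$ | $\sigma^\beta$ | $\sigma^{-\beta}$ |
| $Z^2$ | $-\bar v_2$ | $\sigma^\beta$ | $\sigma^{-\beta}$ |
| $Z^3$ | $-\bar v_3$ | $\sigma^\beta$ | $\sigma^{-2\beta}$ |

The exceptional term is $\theta_0^{-1}(H^2u)\cdot\nabla(R^*/g)$. It is the only one containing a derivative of $u$ of parabolic order four. After division by $\omega_3=\lambda_1\lambda_2\sigma^e/\theta_0$, it is at most
$$
C\sigma^{-1/2}(\lambda_1\lambda_2)^{-1}|H^2u|\lesssim\sigma^{2\beta-10-2r}|H^2u|.
$$
By (5.11) we conclude that
$$
\|\sigma^b\mathcal F\|_p\lesssim1,\qquad b=B-10+2r-2\beta. \tag{5.15}
$$

**Dissipation.** Make the constant invertible change of variables $D_i=X_i-X_{i+1}$ and $D^i_j=X^i_j-X_0$, with $D^i_0=0$. Write $\mathbf D$ for the resulting vector. Put $\lambda_4=0$ and $T_i=D_0+\dots+D_i+D^i_{d_i}$. The principal terms of (5.14) become
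$$
-\lambda_iT_i+\lambda_{i+1}T_{i+1}\quad\text{for }D_i,\qquad\quad \theta_2(D^i_{j-1}-D^i_j)+\lambda_0T_0\quad\text{for }D^i_j .
$$
Take the scalar product with $\mathbf D$. Each chain gives a negative definite form, since
$$
\sum_jD^i_j(D^i_{j-1}-D^i_j)=-\tfrac12\sum_j(D^i_j-D^i_{j-1})^2-\tfrac12(D^i_{d_i})^2.
$$
We also get the terms $-\lambda_iD_i^2$.

Assign the rate $\lambda_i$ to $D_i$ and the rate $\theta_2$ to $D^i_j$. By the ordering of the rates, every remaining product has a coefficient that is $o(1)$ times the geometric mean of the rates of its two factors. These products are absorbed by Young's inequality.

The $O$-terms in (5.14) are absorbed as well, because $H|\mathbf D|^2=2\mathbf D\cdot H\mathbf D-2|\nabla\mathbf D|^2$ and $\sigma^{-2P}=o(\lambda)$. Therefore
$$
H|\mathbf D|^2+c\lambda|\mathbf D|^2\le C|\mathbf D||\mathcal F| .
$$
Multiply by $\sigma^{bp}\lambda^{p-1}|\mathbf D|^{p-2}$ and integrate. We have $|\mathbf D|^{p-2}H|\mathbf D|^2\ge\frac2pH|\mathbf D|^p$ and $\mathbf D(t_0)=0$. Derivatives of the weight cost $O(\sigma^{-1})=o(\lambda)$. Hölder's inequality then gives
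$$
\|\sigma^b\lambda X\|_p\lesssim\|\sigma^b\mathcal F\|_p\lesssim1 .
$$

Finally, (4.6) gives $|\mathcal D\tilde v|\lesssim\sigma^{e_v}(\theta_2|X|+|\mathcal F|)$, with $\mathcal D_g$ in place of $\mathcal D$ for $v_1$. So (5.3) yields
$$
\|\sigma^{B''-3\beta-e_v}\tilde v\|_p+\|\sigma^{B''-2\beta-e_v}\partial^{\le2}\tilde v\|_p\lesssim1,\qquad B''=B-4+3r .
$$
For both families of units, $B''\le B'-4$. Hence the left side of (B4) is $O(\delta^4)$.

### 5.6 The velocity: improvement of (B1)

Let $w=u-u_*$, $\mathcal L=H+\kappa$ and $\mathcal B(a,b)=\mathbb P\operatorname{div}(a\otimes b+b\otimes a)$. The nonoscillating part of $u_*\cdot\nabla u_*$ is the gradient $\frac12\sum Y_j\cdot\nabla Y_j$. Consequently
$$
\mathcal Lw+\mathcal B(u_*,w)+\tfrac12\mathcal B(w,w)=\mathbb P(\tilde f+A),
$$
where $A$ is an oscillation of order $-43$. Using $|w|\le1$, (5.10) and heat semigroup smoothing in Duhamel's formula, we obtain successively
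$$
\|w(t)\|_{C^{3/4}}\lesssim\tau^{-44},\qquad \|w(t)\|_{C^{3/2}}\lesssim\tau^{-66},\qquad \|\mathcal Lw(t)\|_\infty\lesssim\tau^{-88}.
$$
Set $W=w+\mathcal B(\Xi,w)-\mathbb PA'$. By (2.1) and (4.1), $W-w=O(\tau)$. Moreover,
$$
\mathcal LW=-\tfrac12\mathcal B(w,w)+\mathcal B(H\Xi-u_*,w)+\mathcal B(\Xi,\mathcal Lw)-2\sum_l\mathcal B(\partial_l\Xi,\partial_lw)+\mathbb P(\tilde f+A-\mathcal LA').
$$
The right side is a bounded field plus $\mathbb P\operatorname{div}$ of a bounded tensor. Since $\|\mathrm e^{t\Delta}\mathbb P\operatorname{div}\|_{L^\infty\to L^\infty}\lesssim t^{-1/2}$ and $W(t_0)=0$, we get $|w|\lesssim|t_0|^{1/2}\lesssim\delta$.

### 5.7 The energy: improvement of (B2)

For a function $J$, put $J^\sharp=J-\Xi\cdot\nabla J$. Then
$$
D_tJ^\sharp=\partial_tJ+(u-\partial_t\Xi)\cdot\nabla J-\Xi\cdot\nabla\partial_tJ-u\cdot\nabla(\Xi\cdot\nabla J). \tag{5.16}
$$
Suppose $|\partial_t^i\nabla^jJ|\lesssim\sigma^{a-i-j\gamma}$ for $i\le1$ and $j\le3$. Then (B1) and (4.1) show that
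$$
D_tJ^\sharp\ \text{ and }\ \mathcal DJ^\sharp\ \text{ both equal }\ \partial_tJ+O(\sigma^{a-1+\epsilon}). \tag{5.17}
$$

Multiply the first equation of (4.9) by $2\theta_0$. The signal units contribute $O(1)$. By (5.6) and (5.9),
$$
2\theta_0\mathcal D\theta_0=-2\sum_{\text{force units}}R^*\mathcal D_g(R^*/g)+O(\sigma^{-2\beta}).
$$
Replacing $\mathcal D_g$ by $D_t$ on the right costs $O(\sigma^{19-2\beta})$. We also have
$$
2R^*D_t(R^*/g)=D_t\big((R^*)^2/g\big)+(R^*)^2\,u\cdot\nabla(1/g).
$$
By (4.7), the last terms sum to $2u\cdot f_*=2u_*\cdot f_*+O(\sigma^{20-2\beta})$. By (4.2),
$$
-2u_*\cdot f_*=\partial_tE+A+O(\sigma^{-2\beta-1/2}),
$$
where now $A$ is an oscillation of order $-2\beta-1$. With $\mathcal C=A'-\sum_{\text{force units}}(R^*)^2/g$, we arrive at
$$
2\theta_0\mathcal D\theta_0=\partial_tE+D_t\mathcal C+O(\sigma^{-2\beta-1/2}). \tag{5.18}
$$
Here $|\nabla^j\mathcal C|\lesssim\sigma^{1-2\beta-j\gamma}$ for $j\le2$, and $\mathcal C(t_0)=0$.

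Define positive functions $\theta_\pm$ by
$$
\theta_\pm^2=\big(E\pm\sigma^{-2\beta+3\epsilon/4}\big)^\sharp+\mathcal C .
$$
By (4.4), $\theta_\pm^2=(1+o(1))E$ and $|\nabla^j\theta_\pm^2|\lesssim\sigma^{-j\gamma}E$ for $j\le2$. Hence $\theta_\pm\Delta\theta_\pm=O(\sigma^{-2\beta-1+\epsilon})$, and (5.17) gives
$$
2\theta_\pm\mathcal D\theta_\pm=\partial_tE+D_t\mathcal C\pm\partial_t\sigma^{-2\beta+3\epsilon/4}+O(\sigma^{-2\beta-1+\epsilon}).
$$
The term $\partial_t\sigma^{-2\beta+3\epsilon/4}$ is positive and dominates the errors here and in (5.18). So $\theta_0$ cannot touch $\theta_+$ or $\theta_-$ for a first time. This proves (5.1). In particular, $\theta_0/\Theta_0=1+O(\sigma^{\epsilon/4})$.

Now $\mathcal D\theta_1=\partial_t\Theta_1+O(\sigma^{-\beta+\epsilon/4})$. By (5.17) and the maximum principle, $\theta_1$ lies between the functions $(\Theta_1\pm\sigma^{1-\beta+\epsilon/8})^\sharp$. In the same way, $\theta_2$ lies between $(\Theta_2\pm\sigma^{2-\beta+\epsilon/16})^\sharp$. This improves (B2).

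Finally, $\mathcal Dv_3=O(\sigma^{-2B-1})$, so comparison gives $|v_3|\le(\sigma^{-2B-1})^\sharp$. Together with the earlier bounds, this shows that every unknown except $\theta_0$ is $O(\sigma^{1-\beta})$.

### 5.8 The signals: improvement of (B3) and transversality

We have $\rho\lesssim\tau\langle y\rangle^2$ and $|\Omega\Pi|\lesssim\tau\langle y\rangle^C$. So (B3) and (5.7) give
$$
(D_t-\Delta)\xi=J_0,\qquad |\xi|\lesssim\tau^N\langle y\rangle^C,\qquad |J_0|\lesssim\tau^{N+1}\langle y\rangle^C .
$$
The gradient estimate on backward parabolic cylinders of radius $\tau^{21}$ gives $|\nabla\xi|\lesssim\tau^{N-21}\langle y\rangle^C$. Near $t_0$ this uses the bound on the initial data.

Since $u$ and $\Xi$ are divergence-free,
$$
H(\xi+\Xi\cdot\nabla\xi)=J_0+\operatorname{div}J_1,\qquad J_1=(H\Xi-u)\xi+\Xi(J_0-u\cdot\nabla\xi)-2\sum_l\partial_l\Xi\,\partial_l\xi .
$$
By (B1) and (4.1), $|J_1|\lesssim\tau^N\langle y\rangle^C$. As $\sqrt\tau\lesssim\delta$, in the variables $(s,y)$ this becomes
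$$
\partial_s\hat\xi=(\Delta-\tfrac12y\cdot\nabla+N)\hat\xi+\hat J_0+\operatorname{div}\hat J_1,\qquad |\hat J_0|+|\hat J_1|\lesssim\delta\langle y\rangle^C. \tag{5.19}
$$
Pair (5.19) with $\hat\xi_\pm$ and integrate the divergence by parts. The spectral gap gives
$$
\frac d{ds}\|\hat\xi_+\|^2\ge\tfrac12\|\hat\xi_+\|^2-C\delta\|\hat\xi_+\|,\qquad \frac d{ds}\|\hat\xi_-\|^2\le-\tfrac14\|\hat\xi_-\|^2+C\delta^2 .
$$
The first inequality proves the transversality claim of Proposition 4. The second, together with (B5), gives $\|\hat\xi\|\lesssim\delta^{1/2}$.

Local boundedness for (5.19) now gives $|\hat\xi|\lesssim\delta^{1/2}$ on each fixed ball. Hence, for every fixed $R_0\ge1$,
$$
|\psi|\le C(R_0)\,\delta^{1/2}\rho^{k+N}\qquad\text{where }\phi\le2R_0\tau. \tag{5.20}
$$

In the region $\phi\ge2R_0\tau$ we use the barrier $J=(\phi-R_0\tau)^{k+N}$. There
$$
J\asymp\rho^{k+N},\qquad \partial_tJ\gtrsim R_0\rho^{k+N-1},\qquad |\nabla^jJ|\lesssim\rho^{k+N-j/2},
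$$
with constants independent of $R_0$. Fix $R_0$ large. Then (5.16) gives $\mathcal DJ^\sharp\ge\rho^{k+N-1}$ for small $\delta$.

On the other hand, $\operatorname{Re}\Omega\le0$ and (5.7) give $\mathcal D|\psi|\lesssim\rho^{k+N+1}$ wherever $\psi\ne0$. In this region $\psi(t_0)=0$, and (5.20) controls $\psi$ on the lateral boundary. The maximum principle yields $|\psi|\le\delta^{1/3}J^\sharp$. This improves (B3) and completes the proof of Proposition 4. ∎

## 6. Proof of Theorem 1

**Choice of the datum.** By Proposition 4 and continuity, the solution with parameter $\mathbf a$ exists and satisfies (B1)–(B4) as long as $t<0$ and (B5) holds.

Suppose that for every $\mathbf a$ in the closed ball of radius $\delta^{1/2}$ in $\mathcal H$, equality in (B5) occurs at a first time $t_*(\mathbf a)<0$. Transversality makes $t_*$ continuous. Then $\mathbf a\mapsto\hat\xi_+(t_*(\mathbf a))$ is a continuous map from the ball to its boundary sphere. It is the identity on the sphere, where $t_*=t_0$. This contradicts Brouwer's theorem.

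Hence for some $\mathbf a$ the solution is smooth on $[t_0,0)$ and satisfies the conclusions of Proposition 4 there.

**The Navier–Stokes solution.** On $[-\delta^2,0)$ the system is admissible. Proposition 3 gives a closed manifold $M$ and a smooth solution $U$ of (NS). By (4.3) and Proposition 4,
$$
|U|^2=G+O(\sigma^{-2\beta+\epsilon/2}). \tag{6.1}
$$
Let $S$ be the fibre over $x=0$. We have $G\le G(t,0)=\tau^{-2\beta}$ and $G\lesssim\sigma^{-2\beta}$, so (6.1) proves (a).

Since $2\beta=\gamma n$, the error in (6.1) is at most $C|x|^{-n+\epsilon/(2\gamma)}$. The integral of this function over $\mathbb T$ is $O(\delta^{\epsilon/2})$.

Let $c_0=\int_{\mathbb R^n}\bar G>0$, which does not depend on $\delta$. As $\tau^\gamma=o(\ell)$, we have $\int_{\mathbb T}G\,dx=c_0+o(1)$ uniformly in $t$. As $t\uparrow0$, the measures $G\,dx$ converge to $c_0$ times the Dirac mass at $0$, and $G\to0$ locally uniformly away from $0$.

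Normalize integrals over $M$ so that the volume pushes forward to $dx$. Then, for every neighbourhood $\mathcal O$ of $S$,
$$
\|U(-\delta^2)\|_{L^2}^2=c_0+o(1),\qquad \liminf_{t\uparrow0}\int_{\mathcal O}|U(t)|^2\ge c_0-C\delta^{\epsilon/2}.
$$
This gives (b) for small $\delta$.

Finally, $U$ is bounded in $L^2$, and by (NS) its time derivative is bounded in a negative Sobolev space. So $U(t)$ has a weak $L^2$ limit $U_T$. By (6.1), $|U_T|^2\le C|x|^{-n+\epsilon/(2\gamma)}$ almost everywhere. Thus $\|U_T\|_{L^2}^2=O(\delta^{\epsilon/2})$, which gives (c).

Shifting time by $T=\delta^2$ completes the proof. ∎
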